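\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\ph}{\varphi}
\newcommand{\tP}{\widetilde\Psi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Free boundary minimal annuli lie in four dimensions]{Every free boundary minimal annulus or M\"obius band in the ball lies in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every free boundary minimal annulus or M\"obius band in the unit ball $\B^n$ lies in a four-dimensional linear subspace. No symmetry, embeddedness or spectral hypothesis is made, and the bound is sharp. We also prove that the Schwarzian derivative of its Gauss map solves the stationary fifth-order KdV equation, so all these surfaces come from hyperelliptic curves of genus at most two. As an application, the critical catenoid is the unique free boundary minimal annulus of least area, in every dimension.
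\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected surface with boundary, with a conformal structure. A \emph{free boundary minimal surface} is a nonconstant conformal harmonic map $u:\Sigma\to\B^n$, smooth up to the boundary, such that along $\partial\Sigma$ we have $|u|=1$ and the conormal derivative of $u$ is parallel to $u$. Branch points and self-intersections are allowed.

\subsection*{What was known}
Nitsche \cite{N} for $n=3$, and Fraser and Schoen \cite{FS15} for all $n$, proved that free boundary minimal disks are planar. For the next two topological types, the annulus and the M\"obius band, the known classification theorems need an extra hypothesis.

\begin{itemize}
\item If the coordinates are \emph{first} Steklov eigenfunctions, the surface is the critical catenoid in $\B^3$ or the critical M\"obius band in $\B^4$ (Fraser--Schoen \cite{FS16}).
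\item If the induced metric is \emph{$S^1$-invariant}, the surface belongs to an explicit list of examples in $\B^3$ and $\B^4$ (Fraser--Sargent \cite{FSa}, building on Fan--Tam--Yu \cite{FTY}).
\item An \emph{embedded} annulus in $\B^3$ is the critical catenoid (Parise--Zhu \cite{PZ}; as reported there, this was obtained independently by Chodosh and Gianocca). There are no M\"obius bands in $\B^3$ (Toro Cardona \cite{TC}).
\end{itemize}

Without such hypotheses there are more examples. Fern\'andez, Hauswirth and Mira \cite{FHM}, and Kapouleas and McGrath \cite{KM}, constructed infinitely many non-rotational immersed annuli in $\B^3$. The classification of all free boundary minimal annuli is posed as an open problem in \cite{FHM}. To our knowledge, no bound on the codimension of a general annulus or M\"obius band was known. Nor was it known, even in $\B^3$, that these surfaces belong to a finite-dimensional family.

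\subsection*{What is new}
We first show that the dimension bound in the Fraser--Sargent classification holds with no symmetry at all. We regard a M\"obius band as an annulus by passing to its orientable double cover.

\begin{thm}\label{thm1}
Every free boundary minimal annulus or M\"obius band in $\B^n$ lies in a linear subspace of dimension at most four. If it does not lie in a subspace of dimension three, then $u=2\Re G$, where $G$ is a single-valued holomorphic null curve from the annulus into a quadric
\[
\{G\in\C^4: G_1^2+G_2^2+G_3^2+G_4^2=c\},\qquad c<0 .
\]
\end{thm}

The examples of \cite{FS16,FSa} show that four is optimal. Our second result puts all these surfaces into one finite-dimensional family. Write the annulus as $\{0\le \Im z\le T\}/p\mathbb Z$. Recall that the Gauss map of a minimal surface in $\R^4$ is a pair of meromorphic functions.

\begin{thm}\label{thm2}
Let $u$ be a nonplanar free boundary minimal annulus or M\"obius band in $\B^n$. Let $g$ be its Gauss map if it lies in $\R^3$, and either component of its Gauss map otherwise. Let $V=-\frac12\{g,z\}$, where $\{g,z\}$ is the Schwarzian derivative. Then $V$ is holomorphic and, for some constants $c_1,c_2,c_3$,
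\begin{equation}\label{kdv}
V''''-10VV''-5(V')^2+10V^3+c_1(V''-3V^2)+c_2V+c_3=0 .
\end{equation}
The components of $\partial u/\partial z$ are linear combinations of products $\psi_1\psi_2$, where $\psi_1''=V\psi_1$ and $\psi_2''=(V-\varepsilon)\psi_2$. Here $\varepsilon$ is a real constant, equal to zero in the three-dimensional case.
\end{thm}

Equation \eqref{kdv} is the stationary fifth-order KdV equation. Its solutions are the algebro-geometric potentials with spectral curve of arithmetic genus at most two, which are given by theta functions and their degenerations \cite[Chapter 1]{GH}. So the classification problem, in every dimension, reduces to a boundary and period problem within one explicit finite-dimensional family. We do not solve that last problem here. In particular, we do not decide whether genus two occurs.

Both theorems are in contrast with the closed case. Minimal tori can be linearly full in spheres of arbitrarily large dimension \cite{Br}, and minimal tori in $S^3$ can have arbitrarily large spectral genus \cite{Ca}.

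Combining Theorem \ref{thm1} with \cite{PZ} and \cite{FS13} gives the following.

\begin{cor}\label{cor}
Let $n\geq3$.
\begin{enumerate}
\item[(a)] The critical catenoid is the only free boundary minimal annulus in $\B^n$ of area less than $2\pi$. In particular it is the unique one of least area.
\item[(b)] An embedded free boundary minimal annulus in $\B^n$ is the critical catenoid if $\int_\Gamma u\,ds\ne0$ for a boundary component $\Gamma$. This holds, for instance, if $\Gamma$ lies in an open hemisphere.
\item[(c)] Let $k\ge1$. If a smooth metric on the annulus or M\"obius band maximizes the $k$-th normalized Steklov eigenvalue, then at most four $k$-th eigenfunctions realize it as a free boundary minimal surface, conformally and homothetically on the boundary.
\end{enumerate}
\end{cor}

\subsection*{Method}
We express the free boundary condition as a gauge equivalence between a holomorphic and an antiholomorphic family of flat connections, depending on a parameter $\lambda$. Crossing the annulus and returning defines a holonomy $N(\lambda)$. The argument principle forces an eigenvalue of $N(\lambda)$ to equal $1$ along a sequence of real $\lambda$. By Jensen's formula, this sequence accounts for all but a bounded number of the zeros that the growth of $N$ allows. The few remaining zeros bound the dimension. A second count of the same kind bounds the genus.

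The use of two commuting holonomies follows Hitchin \cite{H}. Boundary gauge matrices go back to Sklyanin \cite{Sk}; Kilian and Smith \cite{KS} used them to prove finite type for the boundary problem that governs free boundary constant mean curvature annuli in $\B^3$. Our gauge is a complex version of the bicycle correspondence studied in \cite{BLPT}.

\section{Preliminaries}

We lift $u$ to the strip $\mathcal S=\{z=\theta+it:0\le t\le T\}$, where it has period $p$ in $\theta$. We call the lines $t=0$ and $t=T$ the bottom and the top. A dot denotes the complex \emph{bilinear} product, and $\dagger$ the conjugate transpose. A prime denotes $\partial_\theta$, which is $\partial_z$ on holomorphic functions. Constants $C$ may depend on $u$, but not on the spectral parameter. We use freely that a holomorphic function vanishing on a boundary interval vanishes identically.

Put $\ph=\partial_zu$. It is holomorphic and $\ph\cdot\ph=0$. On $\partial\mathcal S$ we have $u_t=\rho u$, and $\rho$ is nowhere zero by the Hopf lemma applied to $|u|^2$. Thus
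\begin{equation}\label{bc}
|u|=1,\qquad 2\ph=u'-i\rho u,\qquad |u'|=|\rho|>0\qquad\text{on }\partial\mathcal S .
\end{equation}

As in \cite{FS15}, consider $\ph'\cdot\ph'$. On $\partial \mathcal S$ we have $u''=-\rho^2u+(\rho'/\rho)u'+w$ with $w\perp u,u'$, and \eqref{bc} gives $4\ph'\cdot\ph'=|w|^2$. A periodic holomorphic function that is real on $\partial\mathcal S$ is constant. If this constant is zero, then $w=0$ and the bottom curve lies in a $2$-plane through the origin. By \eqref{bc}, $\ph$ then takes values in the complexification of that plane, so $u$ is planar.

\emph{Until Section \ref{sec:cor} we assume that $u$ is not planar.} After multiplying $z$ by a positive constant we have $\ph'\cdot\ph'=1$. Differentiating,
\begin{equation}\label{gram}
\ph\cdot\ph=\ph\cdot\ph'=\ph'\cdot\ph''=\ph\cdot\ph'''=0,\qquad \ph'\cdot\ph'=1,\qquad \ph\cdot\ph''=-1 .
\end{equation}
So $\ph,\ph',\ph''$ span a nondegenerate three-dimensional subspace of $\C^n$ at each point. In particular $u$ is an immersion.

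We need two elementary facts from function theory.

\begin{lemma}\label{arg}
Let $f$ be holomorphic in $\mathcal S$ and continuous up to the boundary, with $f(z+p)=e^{p\ell}f(z)$ for some $\ell\in\R$. Suppose that on each boundary line $f$ takes values in an open half-plane whose boundary passes through $0$. Then $f$ has no zeros. For any continuous branch of $\arg f$, the mean over a period on the top exceeds the mean on the bottom by $\ell T$.
\end{lemma}

\begin{proof}
The periodic function $e^{-\ell z}f$ has winding number zero on both boundary circles. So it has no zeros and has a periodic logarithm. By Cauchy's theorem, the mean of this logarithm is the same on the top and the bottom.
\end{proof}

\begin{lemma}\label{count}
Let $A>0$, and let $d,j_0$ be positive integers. Let $\mathcal D$ be a divisor in $\C\setminus\{0\}$ consisting, for each $j\ge j_0$, of $d$ points (repetitions allowed) of modulus $r_j^2$, where $0<Ar_j\le j+C/j$. Let $f\not\equiv0$ be an entire function that vanishes on $\mathcal D$ and satisfies
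\[
|f(w)|\le Cr^ae^{r\chi(\arg w)}\qquad\text{for large } r=|w|^{1/2},
\]
where $\chi$ is continuous with mean $2dA$. Then $f=hQ$, where $h(w)=\prod_{w_i\in\mathcal D}(1-w/w_i)$ and $Q$ is a polynomial with
\[
\deg Q\le \tfrac a2+d\,(j_0-\tfrac12).
\]
\end{lemma}

\begin{proof}
Apply Jensen's formula on $|w|=r^2$. The mean of $\log|f|$ is at most $2dAr+a\log r+C$. By Stirling's formula, $\mathcal D$ contributes at least
\[
2d\sum_{j_0\le j\le Ar}\log\frac{Ar}{j+C/j}\ \ge\ 2d\bigl(Ar-(j_0-\tfrac12)\log r\bigr)-C .
\]
Each further zero contributes $2\log r+O(1)$. So there are at most $a/2+d(j_0-\frac12)$ further zeros. Since $f$ has order at most $1/2$, Hadamard's factorization theorem finishes the proof.
\end{proof}

\section{The holonomy across the annulus}

Write vectors of $\C^{n+1}=\C^n\oplus\C e_0$ as $(\xi,f)$. For $a\in\C^n$ define the skew map $\hat a(\xi,f)=(fa,-a\cdot\xi)$. Put $J(\xi,f)=(\xi,-f)$, so that $J\hat aJ=-\hat a$. For $\lambda\in\C$ consider the equations
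\begin{align}
\partial_z\Psi&=\lambda\hat\ph\,\Psi, &&\Psi\text{ holomorphic},\label{hol}\\
\partial_{\bar z}\tP&=-\lambda\hat{\bar\ph}\,\tP, &&\tP\text{ antiholomorphic}.\label{anti}
\end{align}
Note that $\tP$ solves \eqref{anti} exactly when $J\overline{\tP}$ solves \eqref{hol} with parameter $\bar\lambda$.

On $\partial\mathcal S$, for $\lambda\ne\pm2i$, define
\begin{equation}\label{K}
K=\bigl(I-\tfrac\lambda2\hat u\bigr)\bigl(I+\tfrac\lambda2\hat u\bigr)^{-1}=I+\frac{2\lambda^2\hat u^2-4\lambda\hat u}{\lambda^2+4}\ \in SO(n+1,\C).
\end{equation}
Here $-\hat u^2$ is the orthogonal projection onto the span of $u$ and $e_0$. The relation $(\tilde\xi,\tilde f)=K(\xi,f)$ is equivalent to
\begin{equation}\label{Kcomp}
\tilde\xi-\xi=-\tfrac\lambda2(f+\tilde f)\,u,\qquad \tilde f-f=\tfrac\lambda2\,u\cdot(\xi+\tilde\xi).
\end{equation}

\begin{lemma}\label{gauge}
Along $\partial\mathcal S$ we have $K'=-\lambda(\hat{\bar\ph}K+K\hat\ph)$. Thus, along either boundary line, $K$ maps solutions of \eqref{hol} to solutions of \eqref{anti}.
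\end{lemma}

\begin{proof}
We have $K'=-\lambda(I+\frac\lambda2\hat u)^{-1}\hat u'(I+\frac\lambda2\hat u)^{-1}$. So we must show that $\hat u'$ equals
\[
(I+\tfrac\lambda2\hat u)\hat{\bar\ph}(I-\tfrac\lambda2\hat u)+(I-\tfrac\lambda2\hat u)\hat\ph(I+\tfrac\lambda2\hat u)
=\hat u'+\tfrac\lambda2[\hat u,\hat{\bar\ph}-\hat\ph]-\tfrac{\lambda^2}4\hat u\hat u'\hat u .
\]
The commutator vanishes because $\bar\ph-\ph=i\rho u$. The last term vanishes because $u\cdot u'=0$.
\end{proof}

We define two operators on the space of solutions of \eqref{hol}. The first is the monodromy $M\Psi=\Psi(\cdot+p)$. For the second, let $\tP$ be the solution of \eqref{anti} that equals $K\Psi$ on the top. Let $N\Psi$ be the solution of \eqref{hol} that equals $K^{-1}\tP$ on the bottom. All coefficients are periodic, so $MN=NM$.

Evaluating solutions at a bottom point $\theta$ represents $N$ by the matrix
\[
N(\theta,\lambda)=K(\theta)^{-1}\,\widetilde P^{-1}\,K(\theta+iT)\,P\ \in SO(n+1,\C),
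\]
where $P$ and $\widetilde P$ are the transports of \eqref{hol} and \eqref{anti} from $\theta$ to $\theta+iT$. We usually fix $\theta$ and omit it.

\begin{lemma}\label{Nprops}
We have $N(-\lambda)=JN(\lambda)J$, and $N(\lambda)=I+O(\lambda^2)$ as $\lambda\to0$. For every $m$, the function $(\lambda^2+4)^2\Lambda^m(N-I)$ is entire.
\end{lemma}

\begin{proof}
The symmetry holds for each factor of $N$. The coefficient of $\lambda$ in $N$ is $\hat a$, where
\[
a=u(\theta)-u(\theta+iT)+2\Re\int_\theta^{\theta+iT}\ph\,dz=0 .
\]
In a basis independent of $\lambda$, the matrix $K$ is diagonal with entries $\frac{2-i\lambda}{2+i\lambda},\frac{2+i\lambda}{2-i\lambda},1,\dots,1$. So all exterior powers of $K^{\pm1}$ have at most simple poles at $\pm2i$, and those of $N$ have at most double poles. Finally, $\Lambda^m(N-I)$ is a linear expression in $\Lambda^0N,\dots,\Lambda^mN$.
\end{proof}

Write $\lambda=\mu^2$, and let $e^{p\ell(\lambda)}$ be the spectral radius of $M$. The function $\ell$ is continuous and nonnegative, and $\ell(0)=0$.

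\begin{lemma}\label{growth}
For large $|\lambda|$ and every $m$,
\[
|\Lambda^m(N-I)|\le C|\mu|^2e^{2T(|\Re\mu|+|\Im\mu|)} .
\]
For large real $\mu$ we have $\ell(\mu^2)\ge\mu-C/\mu$. The transport of \eqref{hol} between any two points has order at most $1/2$ in $\lambda$.
\end{lemma}

\begin{proof}
Choose a smooth periodic frame $b_4,\dots,b_n$ of $\{\ph,\ph',\ph''\}^\perp$. Give $\Psi=(\xi,f)$ the coordinates
\[
x_0=f,\quad x_1=\mu\,\ph\cdot\xi,\quad x_2=\ph'\cdot\xi,\quad x_3=\mu^{-1}\ph''\cdot\xi,\quad x_j=b_j\cdot\xi\quad(j\ge4).
\]
By \eqref{gram}, $\xi=-\mu x_3\ph+O(|x|)$. Since $\ph'''\cdot\ph=0$ and $db_j\cdot\ph=0$, equation \eqref{hol} becomes
\[
x_0'=-\mu x_1,\quad x_1'=\mu x_2,\quad x_2'=\mu x_3,\quad x_3'=-\mu x_0+O(|x|/|\mu|),\quad |dx_j|=O(|x|)\quad(j\ge4).
\]
The leading term is $\mu\mathcal A x$, where $\mathcal A$ is a constant normal matrix with eigenvalues $\pm1,\pm i,0,\dots,0$. Gronwall's inequality gives the statement on the order. Applied to exterior powers, it also gives
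\[
\|\Lambda^jP\|\le Ce^{T(|\Re\mu|+|\Im\mu|)}\qquad\text{for all }j,
\]
in the Hermitian norms $\|\Psi\|=|x|$ at the two endpoints. The same bound holds for $\widetilde P^{-1}$ in the norms $\|\cdot\|_\sim$ defined with $\bar\ph$ in place of $\ph$.

Uniformly in $\mu$, the norm $\|\Psi\|$ is equivalent to
\[
|f|+|\mu|\,|\ph\cdot\xi|+\operatorname{dist}(\xi,\C\ph)+|\xi|/|\mu| .
\]
By \eqref{K}, $K^{\pm1}=R\mp4\hat u/\lambda+O(|\lambda|^{-2})$, where $R=I+2\hat u^2$. The real orthogonal map $R$ sends $e_0$ to $-e_0$ and, by \eqref{bc}, interchanges $\ph$ and $\bar\ph$. So $R$ is uniformly bounded between $\|\cdot\|$ and $\|\cdot\|_\sim$, in both directions. Between these norms $\hat u$ is $O(|\mu|)$, and any bounded matrix is $O(|\mu|^2)$. Hence $K^{\pm1}$ are uniformly bounded.

It follows that every $\Lambda^jN$, and therefore $\Lambda^m(N-I)$, is bounded by $Ce^{2T(|\Re\mu|+|\Im\mu|)}$ in the coordinates $x$. The map $\Psi\mapsto x$ is a fixed invertible map followed by $\operatorname{diag}(1,\mu,1,\mu^{-1},1,\dots,1)$. So on any exterior power, returning to the standard coordinates costs a factor of at most $C|\mu|^2$.

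Finally let $\mu>0$ and work on the bottom. Split $x=x_++x_\perp$ orthogonally, with $x_+$ in the $1$-eigenspace of $\mathcal A$. This eigenspace involves only $x_0,\dots,x_3$, so
\[
|x_+|'\ge\mu|x_+|-C|x|/\mu,\qquad |x_\perp|'\le C|x| .
\]
For large $\mu$ the cone $|x_\perp|\le|x_+|$ is therefore forward invariant. Solutions in it grow at exponential rate at least $\mu-C/\mu$.
\end{proof}

\section{Forced eigenvalues}\label{sec:forced}

Let $\lambda$ be real. On $\partial\mathcal S$, the matrix $S=JK$ is real and orthogonal, has determinant $-1$, and is the identity on $\{u,e_0\}^\perp$. So it is a reflection. Call a vector $\Psi$ at a boundary point \emph{$S$-real} if $S\bar\Psi=\Psi$, or equivalently $K\Psi=J\bar\Psi$. The $S$-real vectors form a real subspace $\R^n\oplus i\R$, on which the bilinear product is Lorentzian.

If $\Psi$ solves \eqref{hol}, then $K\Psi$ and $J\bar\Psi$ both solve \eqref{anti} along a boundary line. So a solution that is $S$-real at one point is $S$-real along that whole line. We also note:
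\begin{equation}\label{imf}
\text{a nonzero null $S$-real vector $(\xi,f)$ has $\Im f\neq0$.}
\end{equation}
Indeed, \eqref{Kcomp} with $(\tilde\xi,\tilde f)=(\bar\xi,-\bar f)$ gives $\Im\xi=\frac\lambda2(\Im f)u$. If $\Im f=0$, the vector is real in the usual sense and null, hence zero.

By Lemma \ref{growth}, $\lambda_0=\max\{\lambda\ge0:\ell(\lambda)=0\}$ is finite. The monodromy $M$ acts on the Lorentzian space of either boundary line. It lies in the identity component of the Lorentz group, by continuity from $\lambda=0$. So for $\lambda>\lambda_0$ it has simple eigenvalues $e^{\pm p\ell}$, whose eigenlines are null and span a nondegenerate plane. Since $N$ is orthogonal and commutes with $M$, it acts on these lines by $\nu^{\pm1}$, where $\nu(\lambda)$ is holomorphic near $(\lambda_0,\infty)$.

\begin{prop}\label{forced}
On $(\lambda_0,\infty)$ the function $\nu$ is nonconstant and has modulus one. There are distinct numbers $\lambda_j>\lambda_0$, for $j\ge2$, with
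\[
\nu(\lambda_j)=1,\qquad \frac T\pi\sqrt{\lambda_j}\le j+\frac Cj .
\]
\end{prop}

\begin{proof}
Let $\Psi=(\xi,f)$ be the solution with $M\Psi=e^{p\ell}\Psi$. Normalize it to be $S$-real on the bottom, with $|\Psi(0)|=1$ and $\Im f(0)>0$. By \eqref{imf}, $\Im f>0$ on the whole bottom. The eigenvalue is simple, so there is a unique unit complex number $e^{i\gamma}$ such that, on the top, $e^{-i\gamma}\Psi$ is $S$-real and $\Im(e^{-i\gamma}f)>0$. Then $K\Psi=J\bar\Psi$ on the bottom and $K\Psi=e^{2i\gamma}J\bar\Psi$ on the top. By the definition of $N$, we get $\nu=e^{2i\gamma}$.

By Lemma \ref{arg}, $f$ has no zeros in $\mathcal S$. Take the branch of $\arg f$ that lies in $(0,\pi)$ on the bottom. Fix $\gamma\in\R$ by requiring $\arg f-\gamma\in(0,\pi)$ on the top. Then $\gamma$ is continuous in $\lambda$, and Lemma \ref{arg} gives
\begin{equation}\label{gamma}
\gamma=\ell T+m_0-m_T,\qquad m_0,m_T\in(0,\pi).
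\end{equation}
Here $m_0$ is the mean of $\arg f$ on the bottom, and $m_T$ is the mean of $\arg f-\gamma$ on the top.

Let $\lambda\downarrow\lambda_0$ along a sequence for which $\Psi(0)$ converges. The limit solution is nonzero, null and $S$-real on the bottom. By \eqref{imf}, the limit of $m_0$ is less than $\pi$. Since $\ell\to0$, we have $\gamma<\pi$ for some $\lambda>\lambda_0$. On the other hand, $\gamma\to\infty$ as $\lambda\to\infty$. So for each $j\ge2$ there is $\lambda_j$ with $\gamma(\lambda_j)=(j-1)\pi$. By \eqref{gamma}, $\ell(\lambda_j)T<j\pi$, and the lower bound for $\ell$ in Lemma \ref{growth} gives the estimate.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\begin{prop}\label{line}
For generic $\lambda$, the image $\Pi(\lambda)$ of $N(\lambda)-I$ has dimension four. The line $\Lambda^4\Pi(\lambda)$ is spanned by a nowhere vanishing polynomial $\omega(\lambda)$ of degree at most one.
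\end{prop}

\begin{proof}
Let $m$ be the generic rank of $N-I$. It is positive because $\nu$ is nonconstant. It is even because, near $\lambda=0$, $N$ is the exponential of a small skew matrix. Consider the entire matrix function
\[
\mathcal E(\lambda)=(\lambda^2+4)^2\Lambda^m(N-I)\not\equiv0 .
\]

Near $\lambda_j$ there is a holomorphic splitting $N=\operatorname{diag}(\nu,\nu^{-1})\oplus N_1$, and $N_1-I$ has rank at most $m-2$. So $\mathcal E$ is divisible by $(\nu-1)(\nu^{-1}-1)$, and vanishes to order at least two at $\lambda_j$. By Lemma \ref{Nprops}, the same is true at $-\lambda_j$, and $\mathcal E$ vanishes to order at least $2m$ at $0$.

The mean of $2T(|\Re\mu|+|\Im\mu|)$ over a circle is $8T|\mu|/\pi$. So by Lemma \ref{growth}, Lemma \ref{count} applies to the nonzero entries of $\mathcal E$ with
\[
A=T/\pi,\qquad d=4,\qquad j_0=2,\qquad a=10 .
\]
It gives
\[
\mathcal E(\lambda)=h(\lambda)\,\lambda^{2m}\,Q(\lambda),\qquad \deg Q\le 11-2m,
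\]
with $h$ scalar and $Q$ a polynomial matrix. Hence $m\le4$.

Suppose $m=2$. Then $\tr\mathcal E=(\lambda^2+4)^2(2-\nu-\nu^{-1})$ for $\lambda>\lambda_0$. This even entire function has order at most $1/2$ and is polynomially bounded on $\R$. By the Phragm\'en--Lindel\"of principle it is a polynomial. But it is not identically zero and has infinitely many zeros. So $m=4$ and $\deg Q\le3$.

The matrix $Q$ has generic rank one, with image $\Lambda^4\Pi$. Its transpose has the same image, because $N^{\mathsf T}-I=N^{-1}-I$ has image $\Pi$. Let $\omega$ be a polynomial vector without zeros that spans this line. Then $Q$ is a scalar polynomial times $\omega\omega^{\mathsf T}$. Therefore $2\deg\omega\le3$.
\end{proof}

The vector $\omega(\lambda)$ is decomposable, so it defines a $4$-plane $\Pi(\lambda)$ for every $\lambda$. These planes have three properties.
\begin{enumerate}
\item[(P1)] $J\Pi(\lambda)=\Pi(-\lambda)$, by Lemma \ref{Nprops}.
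\item[(P2)] $S\overline{\Pi(\lambda)}=\Pi(\lambda)$ for real $\lambda$. Indeed, in that case $\widetilde P=J\bar PJ$. So $N=S(\theta)\bar P^{-1}S(\theta+iT)P$, and $S\bar NS=N^{-1}$.
\item[(P3)] For $\lambda>\lambda_0$, $\Pi(\lambda)$ contains the eigenlines of $M$ with eigenvalues $e^{\pm p\ell}$. This is because $\nu\neq1$ generically.
\end{enumerate}

Now let the base point $\theta$ vary. Transport $\omega$ from $0$ to $\theta$ by \eqref{hol}, and call the result $\omega(\theta,\lambda)$. It spans $\Lambda^4\Pi(\theta,\lambda)$, has no zeros, and has order at most $1/2$ in $\lambda$. A zero-free entire function of order less than one is constant. So $\omega(\theta,\cdot)$ is a constant multiple of the polynomial that Proposition \ref{line} gives at $\theta$. Hence $\omega=\omega_0+\lambda\omega_1(\theta)$ with $\omega_0$ constant, and $\omega'=\lambda\hat\ph\,\omega$ becomes
\begin{equation}\label{omega}
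\omega_1'=\hat\ph\,\omega_0,\qquad \hat\ph\,\omega_1=0 .
\end{equation}
Here $\hat\ph$ acts as a derivation. For $\beta\in\Lambda^*\C^n$, with $\iota$ denoting contraction,
\[
\hat\ph\,\beta=-e_0\wedge\iota_\ph\beta,\qquad \hat\ph\,(e_0\wedge\beta)=\ph\wedge\beta .
\]

By (P1), $\omega_0$ and $\omega_1$ lie in opposite eigenspaces of $J$. So $\Pi(0)$ is either $U\oplus\C e_0$ or $U$, for a subspace $U\subset\C^n$. By (P2), $U=\bar U$. In each case we show that $\ph$ takes values in $U$. Then so does $du$, and so does $u$, because $u=u_t/\rho$ on the boundary.

\medskip
\emph{Case 1: $\Pi(0)=U\oplus\C e_0$ with $\dim U=3$.} Here $\omega_0=e_0\wedge\beta$, where $\beta$ spans $\Lambda^3U$, and $\omega_1\in\Lambda^4\C^n$. Contracting $\omega$ with $e_0$ shows that $U\subset\Pi(\lambda)$ for all $\lambda$.

Suppose $\omega_1\ne0$ on an interval of $\theta$. There $\omega_1$ represents the projection of $\Pi(1)$ to $\C^n$, a $4$-plane containing $U$. By \eqref{omega}, $\iota_\ph\omega_1=0$, so $\ph\perp U$ on that interval and hence everywhere. The vectors of $U$ are then constant solutions of \eqref{hol}. So $M$ is the identity on a hyperplane of $\Pi(\lambda)$, contradicting (P3).

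Thus $\omega_1\equiv0$. Now \eqref{omega} gives $\ph\wedge\beta=0$, so $\ph\in U$.

\medskip
\emph{Case 2: $\Pi(0)=U$ with $\dim U=4$.} Here $\omega_0$ spans $\Lambda^4U$ and $\omega_1=e_0\wedge\beta(\theta)$. The plane $\Pi(1)$ projects onto $U$, and $\beta=\iota_{e_0}\omega(\theta,1)\in\Lambda^3\Pi(1)$. So $\beta\in\Lambda^3U$. Since $U=\bar U$ is nondegenerate, $\beta=-\iota_G\omega_0$ for a unique $G(\theta)\in U$. By \eqref{omega}, $G'$ is the orthogonal projection of $\ph$ to $U$, and $\ph\wedge\iota_G\omega_0=0$.

If $G\equiv0$, then $\ph\perp U$ and $M$ is the identity on $\Pi(\lambda)=U$, contradicting (P3). So $G\neq0$ on an interval, and there $\ph\in U\cap G^\perp$. It follows that $\ph\in U$ everywhere, that $G$ extends to $\mathcal S$ as a primitive of $\ph$, and that $\ph\cdot G=0$. In particular $G\cdot G=c$ is constant.

\medskip
This proves the dimension bound. It remains to verify the stated properties of $G$ in Case 2.

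The orthogonal complement of $\Pi(\lambda)$ in $U\oplus\C e_0$ is spanned by $v=(\lambda G,1)$. By (P2), for real $\lambda$ we have $Kv=\tau\,(-\lambda\bar G,1)$ on the bottom, where $\tau\to1$ as $\lambda\to0$. For $\lambda\ne0$, \eqref{Kcomp} reads
\[
G+\tau\bar G=\tfrac12(1+\tau)u,\qquad \tau-1=\tfrac{\lambda^2}2\,u\cdot(G-\tau\bar G).
\]
Letting $\lambda\to0$ gives $u=2\Re G$ on the bottom, hence on $\mathcal S$.

Since $\ph$ is not real, there is a bottom point with $\Im G\ne0$. There the first equation forces $\tau=1$, which says that $iv$ is $S$-real. For $\lambda>\lambda_0$, (P3) shows that $iv$ is orthogonal to a Lorentzian plane. So $iv$ is spacelike, that is, $-(\lambda^2c+1)$ is real and positive. Hence $c<0$.

Finally, differentiating $\ph\cdot G=0$ shows that $G$ spans the orthogonal complement of $\ph,\ph',\ph''$ in $U$. Therefore $G(z+p)=\pm G(z)$. The sign is $+$ because $G'=\ph$ is periodic and nonzero. This proves Theorem \ref{thm1}. \qed

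\section{Proof of Theorem \ref{thm2}}

Theorem \ref{thm1} allows us to pass to $2\times2$ matrices.

\begin{lemma}\label{sl2}
There are a periodic holomorphic map $\Phi$ from $\mathcal S$ to the nonzero nilpotent $2\times2$ matrices, with $\det\Phi'$ a negative constant, and a periodic Hermitian matrix function $H$ on $\partial\mathcal S$, such that
\begin{equation}\label{H}
H'=-(\Phi+\Phi^\dagger),\qquad H\Phi+\Phi^\dagger H=0 .
\end{equation}
\end{lemma}

\begin{proof}
In Case 1, identify $\R^3$ with the traceless Hermitian matrices, so that $x^2=(x\cdot x)I$. Put $\Phi=\ph$ and $H=-u$. Then $\det\Phi'=-1$, and \eqref{H} follows from \eqref{bc}.

In Case 2, identify $\R^4$ with the quaternions. Then $\C^4$ is the space of all $2\times2$ matrices, with $x\cdot x=\det x$ and $\bar x=(\adj x)^\dagger$, where $\adj$ is the adjugate. In particular $\bar G=c(G^\dagger)^{-1}$. Put
\[
\Phi=\ph G^{-1},\qquad H=-uG^{-1}=-I-c(GG^\dagger)^{-1}.
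\]
Then $\tr\Phi=\det\Phi=0$, and $\Phi'=\ph'G^{-1}$ has determinant $1/c$. Next, $H\Phi=u(G^{-1})'=c^{-1}u\adj\ph$. So by \eqref{bc},
\[
c\,(H\Phi+\Phi^\dagger H)=u\adj\ph+\bar\ph\adj u=(u\cdot u')I=0 .
\]
Finally, $H'=-\Phi^\dagger(H+I)-(H+I)\Phi=-(\Phi+\Phi^\dagger)$.
\end{proof}

\subsection*{The holonomy}
We reuse the letters $K,P,\widetilde P,M,N,\ell$ for the system
\begin{equation}\label{sys2}
\partial_z\Psi=E\Phi\Psi,\qquad \partial_{\bar z}\tP=-E\Phi^\dagger\tP,\qquad K=I+EH,\qquad E\in\C .
\end{equation}
By \eqref{H}, $K'=-E(\Phi^\dagger K+K\Phi)$. So $K$ again maps holomorphic solutions to antiholomorphic ones along the boundary. Put
\[
N(\theta,E)=\adj K(\theta)\,\widetilde P^{-1}K(\theta+iT)\,P .
\]
This is entire in $E$. As before, it represents an operator on solutions that commutes with $M$.

In Case 1, the computation in Lemma \ref{Nprops} gives $N=I+O(E^2)$. In Case 2, $N$ is scalar at $E=0$ and at $E=1$. Indeed, at $E=1$ the two equations in \eqref{sys2} have fundamental matrices $G$ and $\bar G$, and $K=-\bar GG^{-1}$.

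\subsection*{Hill's equation}
Let $[\cdot,\cdot]$ be the determinant on $\C^2$. On $\mathcal S$ we can write $\Phi=[s,\cdot\,]\,s$ with $s$ holomorphic, and then $\det\Phi'=-[s,s']^2$. After rescaling $s$ by a constant,
\[
\Phi=q\,[s,\cdot\,]\,s,\qquad [s,s']=1,\qquad q\in\R\setminus\{0\}.
\]
Thus $s''=Vs$, where $V=-\frac12\{s_1/s_2,z\}$ is holomorphic and periodic. If $\Psi$ solves \eqref{sys2}, then $\psi=[s,\Psi]$ satisfies $\psi'=[s',\Psi]$ and
\begin{equation}\label{hill}
\psi''=(V-qE)\psi .
\end{equation}

In Case 1, $s_1/s_2$ is the Gauss map and $\ph=q[s,\cdot\,]s$. In Case 2, $\ph=q[s,G\,\cdot\,]s$ is the product of the column $s$ and a row whose entries solve \eqref{hill} with $E=1$. This column and row give the two components of the Gauss map, with potentials $V$ and $V-q$. This proves the last assertion of Theorem \ref{thm2}. The family of equations \eqref{kdv} is invariant under adding a constant to $V$, so it remains to prove \eqref{kdv} for $V$.

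Put $y(\theta,E)=[s,Ns]$. If $\mathbf\Psi$ is the fundamental matrix with $\mathbf\Psi(0)=I$, then
\[
y=[\mathbf\Psi^{-1}s,\,N(0,E)\mathbf\Psi^{-1}s],
\]
and the entries of $\mathbf\Psi^{-1}s$ are independent solutions of \eqref{hill}. So $y(\cdot,E)\equiv0$ exactly when $N(0,E)$ is scalar. Being a quadratic form in solutions of \eqref{hill}, $y$ satisfies
\begin{equation}\label{sq}
y'''=4(V-qE)y'+2V'y .
\end{equation}

\subsection*{Growth}
Write $-qE=\kappa^2$. In the coordinates $(\kappa\psi,\psi')$, equation \eqref{hill} has coefficient matrix $\kappa\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+O(1/|\kappa|)$. As in Lemma \ref{growth}, it follows that $\ell\ge\kappa-C/\kappa$ for large real $\kappa$. It also follows that $P$ and $\widetilde P^{-1}$ are bounded by $Ce^{T|\Im\kappa|}$ in the respective norms
\[
|\kappa|\,|\Phi\Psi|+|\Psi|,\qquad |\kappa|\,|\Phi^\dagger\tP|+|\tP| .
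\]
By \eqref{H}, $\Phi^\dagger H=-H\Phi$ and $\Phi\adj H=-(\adj H)\Phi^\dagger$. So $K$ and $\adj K$ are $O(|E|)$ between these norms. Since $\Phi s=0$ and $\Phi Ns=qys$, we obtain
\begin{equation}\label{ygrowth}
|y|\le C|\kappa|^3e^{2T|\Im\kappa|} .
\end{equation}

\subsection*{Forced zeros}
Let $\mathcal R$ be the maximal open ray of real $E$, extending to $qE=-\infty$, on which $\ell>0$. It does not contain $0$, nor $1$ in Case 2, because $M=I$ at those points. At its finite endpoint $\ell=0$.

Let $E\in\mathcal R$. Then $\widetilde P^{-1}=P^\dagger$, and the Hermitian forms $K(\theta)$ and $P^\dagger K(\theta+iT)P$ are $M$-invariant. They are nonzero, since $K=0$ and \eqref{H} would make the nonzero nilpotent matrix $\Phi$ skew-Hermitian. In an eigenbasis of $M$ their diagonal entries vanish, because $\ell>0$. So both forms are nondegenerate, and in this basis
\[
N=\det K(\theta)\cdot\operatorname{diag}(\nu,\bar\nu),\qquad \nu\ne0 .
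\]
Here $\nu$ belongs to the expanding eigenline of $M$, and it extends holomorphically to a neighborhood of $\mathcal R$. On $\mathcal R$, the matrix $N$ is scalar exactly when $\nu$ is real.

Now take $E$ in this neighborhood with $\Im E>0$. Let $\Psi$ be the expanding solution, and let $\tP$ be the antiholomorphic solution equal to $K\Psi$ on the bottom. Then $K\Psi=\nu\tP$ on the top. The function $W=\tP^\dagger\Psi$ is holomorphic, and $W(z+p)=e^{2p\ell}W(z)$. Both $W$ on the bottom and $\bar\nu W$ on the top are equal to
\[
|\Psi|^2+\bar E\,\Psi^\dagger H\Psi .
\]
This lies in the fixed open half-plane $\{a+\bar Eb:a>0,\ b\in\R\}$. By Lemma \ref{arg}, $\nu$ has an argument $\Theta$ with $|\Theta-2\ell T|<\pi$. Such an argument is unique, and it is continuous in $E$. Letting $\Im E\downarrow0$, we get a continuous argument $\Theta$ of $\nu$ on $\mathcal R$ with
\[
|\Theta-2\ell T|\le\pi .
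\]

Along $\mathcal R$, $\ell$ runs from $0$ to $\infty$. So for each $j\ge3$ there is $E_j\in\mathcal R$ with $\Theta(E_j)=(j-1)\pi$. There $y(\cdot,E_j)\equiv0$. Also $2\ell(E_j)T\le j\pi$, so $\frac{2T}\pi|qE_j|^{1/2}\le j+C/j$. Since $\Theta$ also takes values outside $\pi\mathbb Z$, we have $y\not\equiv0$.

\subsection*{Conclusion}
The mean of $2T|\Im\kappa|$ over a circle is $4T|\kappa|/\pi$. By \eqref{ygrowth}, Lemma \ref{count} applies in the variable $w=-qE$ with
\[
A=2T/\pi,\qquad d=1,\qquad j_0=3,\qquad a=3 .
\]
So $y$ is the product of a function $h(E)$, independent of $\theta$, and a polynomial in $E$ of degree at most $4$. This polynomial is divisible by $E^2$ in Case 1 and by $E(E-1)$ in Case 2. Therefore \eqref{sq} has a nonzero solution that is a polynomial in $Z=qE$ of degree at most two, with coefficients smooth in $\theta$.

By \eqref{sq}, its leading coefficient is constant. Multiplying by a constant and a power of $Z$, we may take the solution to be $Z^2+f_1Z+f_2$. Comparing coefficients in \eqref{sq} gives, for some constants $a_1,a_2$,
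\[
f_1=\tfrac12V+a_1,\qquad f_2=-\tfrac18(V''-3V^2)+\tfrac12a_1V+a_2,\qquad f_2'''-4Vf_2'-2V'f_2=0 .
\]
The last equation is
\[
\bigl(V''''-10VV''-5(V')^2+10V^3-4a_1(V''-3V^2)+16a_2V\bigr)'=0 .
\]
So \eqref{kdv} holds on the bottom, and hence on $\mathcal S$. \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

In Case 2 of the proof of Theorem \ref{thm1}, $G$ is periodic. So on either boundary component $\Gamma$,
\begin{equation}\label{flux}
\int_\Gamma u\,ds=\pm\int_0^pu_t\,d\theta=\mp2\Im\int_0^pG'\,d\theta=0 .
\end{equation}
An annulus as in (b) therefore lies in $\B^3$. By \cite[Theorem 1.1]{PZ}, every properly embedded free boundary minimal annulus in $\B^3$ is congruent to the critical catenoid. This proves (b).

For (a), recall that the boundary length $L$ is twice the area, and suppose $L<4\pi$. In the planar case each boundary component covers a great circle, which is impossible. In Case 2, \eqref{flux} shows that neither boundary component lies in an open hemisphere. Each then has length at least $2\pi$, which is again impossible. So $u$ is an immersion into $\B^3$.

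We now use a standard monotonicity argument (compare \cite{Bre}). For $a$ in the closed ball put $a^*=a/|a|^2$ and
\[
X(x)=\frac{x-a}{|x-a|^2}+\frac{x-a^*}{|x-a^*|^2},
\]
omitting the second term if $a=0$. This field has nonnegative divergence along every $2$-plane, and $X\cdot x=1$ on the unit sphere. Remove small neighborhoods of the preimages of $a$ and apply the divergence theorem. This gives $L\ge2\pi\,\#u^{-1}(a)$. So $u$ is an embedding, and it is the critical catenoid by \cite{PZ}. The critical catenoid has area $2\pi/t_0<2\pi$, where $t_0\tanh t_0=1$. This proves (a).

For (c), by \cite[Proposition 2.4]{FS13} a smooth maximizing metric has linearly independent $k$-th eigenfunctions $u_1,\dots,u_n$ that define a conformal free boundary minimal surface in $\B^n$, homothetic on the boundary. Theorem \ref{thm1} gives $n\le4$. \qed

\begin{thebibliography}{99}

\bibitem{BLPT} G. Bor, M. Levi, R. Perline and S. Tabachnikov, \emph{Tire tracks and integrable curve evolution}, Int. Math. Res. Not. (2020).

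\bibitem{Bre} S. Brendle, \emph{A sharp bound for the area of minimal surfaces in the unit ball}, Geom. Funct. Anal. 22 (2012).

\bibitem{Br} R. Bryant, \emph{Minimal surfaces of constant curvature in $S^n$}, Trans. Amer. Math. Soc. 290 (1985).

\bibitem{Ca} E. Carberry, \emph{Minimal tori in $S^3$}, Pacific J. Math. 233 (2007).

\bibitem{FTY} X.-Q. Fan, L.-F. Tam and C. Yu, \emph{Extremal problems for Steklov eigenvalues on annuli}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{FHM} I. Fern\'andez, L. Hauswirth and P. Mira, \emph{Free boundary minimal annuli immersed in the unit ball}, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2208.14998.

\bibitem{FSa} A. Fraser and P. Sargent, \emph{Existence and classification of $S^1$-invariant free boundary annuli and M\"obius bands in $\B^n$}, arXiv:1910.03238.

\bibitem{FS13} A. Fraser and R. Schoen, \emph{Minimal surfaces and eigenvalue problems}, Contemp. Math. 599 (2013); arXiv:1304.0851.

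\bibitem{FS15} A. Fraser and R. Schoen, \emph{Uniqueness theorems for free boundary minimal disks in space forms}, Int. Math. Res. Not. (2015).

\bibitem{FS16} A. Fraser and R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. 203 (2016).

\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions, Vol. I}, Cambridge University Press, 2003.

\bibitem{H} N. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. 31 (1990).

\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Free boundary minimal annuli immersed in the unit 3-ball}, arXiv:2212.09680.

\bibitem{KS} M. Kilian and G. Smith, \emph{On the elliptic sinh-Gordon equation with integrable boundary conditions}, Nonlinearity 34 (2021).

\bibitem{N} J. C. C. Nitsche, \emph{Stationary partitioning of convex bodies}, Arch. Ration. Mech. Anal. 89 (1985).

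\bibitem{PZ} D. Parise and J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{Sk} E. K. Sklyanin, \emph{Boundary conditions for integrable equations}, Funct. Anal. Appl. 21 (1987).

\bibitem{TC} C. A. Toro Cardona, \emph{Non-existence of free boundary minimal M\"obius bands in the unit three-ball}, arXiv:2404.11101.

\end{thebibliography}

\end{document}
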